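# Global controllability of a chemotaxis-fluid model by scalar controls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Keller–Segel–Navier–Stokes system with oxygen consumption and no-slip walls, in dimensions two and three. Arbitrarily large data can be driven, in any time, exactly to the homogeneous trajectories and approximately to any nonnegative state with the same mass. The controls are a source of chemical and a force of fixed direction, supported in arbitrarily small open sets. The cells are not controlled directly and both densities remain nonnegative. When the chemotactic force reacts on the fluid, the chemical source alone gives global approximate controllability.

**Résumé.** Pour le système de Keller–Segel–Navier–Stokes avec condition d'adhérence, nous établissons la contrôlabilité globale en temps petit au moyen de deux contrôles scalaires localisés, en préservant la positivité. Lorsque la force chimiotactique agit sur le fluide, la seule source chimique assure la contrôlabilité approchée globale.

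## 1. Introduction and main results

Throughout the paper, $\Omega$ is a bounded connected open subset of $\mathbb R^N$, $N=2$ or $3$, with $C^\infty$ boundary $\Gamma$ and outward unit normal $\nu$. For $T>0$ we put $Q=\Omega\times(0,T)$ and $\Sigma=\Gamma\times(0,T)$. We fix nonempty open sets $\omega_1,\omega_2\subset\Omega$, a unit vector $e$ and a real number $\mu$. With $e_N$ the vertical unit vector, our system is
$$
\left|\begin{array}{ll}
n_t+u\cdot\nabla n-\Delta n=-\nabla\cdot(n\nabla c)&\text{in }Q,\\
c_t+u\cdot\nabla c-\Delta c=-nc+g_1&\text{in }Q,\\
u_t+(u\cdot\nabla)u-\Delta u+\nabla p=ne_N+\mu n\nabla c+g_2e&\text{in }Q,\\
\nabla\cdot u=0&\text{in }Q,\\
\partial_\nu n=\partial_\nu c=0,\quad u=0&\text{on }\Sigma,\\
(n,c,u)(0)=(n_0,c_0,u_0)&\text{in }\Omega.
\end{array}\right.\tag{1.1}
$$
The scalar control $g_i$ is supported in $\omega_i$.

For $\mu=0$, this is the model of Tuval et al. [23] for bacteria of density $n$ which consume oxygen of concentration $c$ in a fluid of velocity $u$. The term $\mu n\nabla c$ is the reaction of the chemotactic force on the fluid. It comes from the self-consistent model of [10], whose sedimentation term we leave out.

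Let $L^q_\sigma$ be the closure in $L^q(\Omega)^N$ of the smooth, compactly supported, divergence-free fields. Our state space is
$$X=L^4(\Omega)\times C(\overline\Omega)\times L^4_\sigma .$$
A state $y=(n,c,u)\in X$ is *admissible with mean $M$* if $n\ge0$, $c\ge0$ and $\frac1{|\Omega|}\int_\Omega n=M$. The mean is conserved by (1.1).

Chaves-Silva and Guerrero [4] proved local exact controllability to the trajectories $(M,M_0e^{-Mt},0)$. Our first result removes their smallness assumption.

**Theorem 1.1.** *Let $T,M,M_0>0$. If $N=3$, assume as in [4] that $e=(1,0,0)$ and $\omega_1\cap\omega_2\ne\emptyset$. For every admissible initial state with mean $M$, there exist $g_1\in L^2(0,T;H^1(\Omega))$, $g_2\in L^2(Q)$ and a strong solution of (1.1) with $n,c\geq0$ such that*
$$(n,c,u)(T)=(M,M_0e^{-MT},0).$$

It rests on the following theorem, in which the target, the direction $e$ and the sets $\omega_i$ are arbitrary.

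**Theorem 1.2.** *Let $T,\eta>0$, and let $y_0,y_1$ be admissible states with the same mean $M\ge0$. There exist $g_i\in C_c^\infty(\omega_i\times(0,T))$ such that the solution $y$ of (1.1) issued from $y_0$ belongs to $C([0,T];X)\cap C^\infty(\overline\Omega\times(0,T])$ and satisfies $n,c\ge0$ and*
$$\|y(T)-y_1\|_X<\eta .$$

In the plane, the local result of [4] needs no control on the fluid. For large data, this depends on $\mu$.

**Theorem 1.3.**

(a) *Let $\mu\neq0$ and $M>0$. Then Theorem 1.2 holds with $g_2=0$, for $N=2$ and $N=3$. For $N=2$, so does Theorem 1.1.*

(b) *Let $\mu=0$, $N=2$ and $u_0\ne0$. There is $T_*=T_*(\Omega,M,u_0)>0$ such that, if $g_2=0$ and $T\le T_*$, no strong solution with $n\ge0$ satisfies $u(T)=0$, whatever $g_1$ is.*

**Remark 1.4.** For $M=0$, Theorem 1.2 contains a statement on the Navier–Stokes equations alone. Together with the local results of [2, 6], it gives their small-time global null controllability with no-slip walls by a force with one component. This is the setting of a question of J.-L. Lions [14]; see [7].

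**Remark 1.5.** We do not prove exact controllability to non-homogeneous trajectories. For $N=3$, we prove neither the exact part of Theorem 1.3(a) nor Theorem 1.3(b).

Let us compare with earlier work. The results of [3] for the Keller–Segel system and of [4] for (1.1) are local. The closest global result is due to Tao and Yang [21], who build on Coron, Marbach and Sueur [7]. They reach positive, possibly non-homogeneous, trajectories and preserve nonnegativity. However, their fluid obeys a Navier slip condition, and they control $n$, $c$ and all components of $u$ on a set meeting every component of $\Gamma$. With no-slip walls, [8] treats the Navier–Stokes equations in a rectangle with the help of a small force distributed everywhere. Global controllability of a fluid through a scalar equation is obtained in [17, 20] for the planar Boussinesq system, on a torus or in a channel with slip, with a control in a strip.

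The main difficulties are the boundary layer, the missing components of the force, and the need to move the cells with a nonnegative $c$. We first allow an arbitrary force in $\omega_2$ and a tangential velocity on the whole wall. In this enlarged system, fast potential flows carry each part of the fluid to the control regions and back without creating a Prandtl layer. In $\omega_1$, travelling waves of chemical rearrange the cells. We then remove the extra controls by oscillations. The wall velocity is produced by the steady streaming of oscillating boundary layers. Each layer is weak enough to be stable and does a small part of the work, and we superpose finitely many of them, on widely separated scales.

Several ingredients are borrowed. Fast potential flows come from the return method of Coron [5] and Glass [13]. Enlarging the set of forces by oscillations is the method of Agrachev and Sarychev [1], used here with wave packets as in convex integration [9]. The streaming velocity (3.9) was computed formally by Rayleigh [19] and Nyborg [18]. The spirals at the end of Section 3 are those of Nash [15]. Weighting a power of the density by a function of the chemical is a known device [22].

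Section 2 contains a stability inequality. Section 3 removes the extra controls on the fluid, and Section 4 treats the enlarged system. The theorems are proved in Section 5. Technical results are collected in two appendices.

## 2. Stability inequality

To prove the approximate controllability statements, we may assume that $\omega_1,\omega_2$ are balls with closure in $\Omega$. If $M=0$, then $n\equiv0$ and we set $\mu=0$. If $\mu\ne0$, we shall end with $g_2=0$, so we may take $\omega_2=\omega_1$.

We write $d=\operatorname{dist}(\cdot,\Gamma)$, $P$ for the Leray projector, $A$ for the Stokes operator, and $\nabla\cdot(a\otimes b)=(b\cdot\nabla)a+a\,\nabla\cdot b$. The enlarged system is (1.1) with
$$g_2e\ \text{ replaced by }F,\qquad u=0\ \text{ replaced by }\ u=b\ \text{ on }\Sigma.\tag{2.1}$$
Here $g_1\in C_c^\infty(\omega_1\times(0,T))$, $F\in C_c^\infty(\omega_2\times(0,T))^N$, and $b\in C_c^\infty(\Sigma)^N$ is tangent to $\Gamma$. Lemma A.1 solves the Cauchy problem and defines a constant $\kappa_0\in(0,1)$.

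Let $X_M$ be the set of admissible states with mean $M$ and $c>0$ on $\overline\Omega$. A *trajectory* is a solution in $C([0,T];X_M)$ which is smooth on $\overline\Omega\times(0,T]$.

Let $T\le1$. Set $\mathcal W=W^{1,6}\times W^{1,6}\times(W_0^{1,6}\cap L^6_\sigma)$, and let $\mathcal W^-$ be the dual of the same space with exponent $6/5$. Put $\mathbb P=(I,I,P)$. For $R=(R_1,R_2,R_3)$, let $\mathcal GR$ solve two Neumann heat equations and the no-slip Stokes system, with right-hand side $R$ and zero initial value.

These operators have maximal $L^q$ regularity for $1<q<\infty$, and the domains of their square roots are $W^{1,q}$ and $W_0^{1,q}\cap L^q_\sigma$; see [11, 12] for the Stokes operator. Hence
$$
\begin{gathered}
\|\mathcal GR\|_{W^{2,1}_6(Q)}\le C\|\mathbb PR\|_{L^6(Q)},\qquad \|r\|_{L^6}^2\le C\|r\|_{\mathcal W}\|r\|_{\mathcal W^-},\\
\|\mathcal GR\|_{L^6(\mathcal W)}+\|\partial_t\mathcal GR\|_{L^6(\mathcal W^-)}\le C\|R\|_{L^6(\mathcal W^-)}.
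\end{gathered}\tag{2.2}
$$
We extend functions by zero to $t<0$ and define $D_hr=\frac12(r-r(\cdot-h))$ and
$$\|r\|_E=\|r\|_{L^6(0,T;W^{1,6})}+\sup_{h>0}h^{-1/2}\|D_hr\|_{L^6(Q)},\qquad \|R\|_*=\|\mathcal GR\|_E .$$

**Lemma 2.1.** *With $C=C(\Omega)$,*
$$\|r\|_{L^\infty(Q)}\le C\|r\|_E,\qquad\|R\|_*\le C\|R\|_{L^6(\mathcal W^-)},\qquad\|D_hR\|_*\le Ch^{1/2}\|\mathbb PR\|_{L^6(Q)}.$$

*Proof.* On a parabolic cylinder of radius $\varrho$ in $\Omega\times(T-1,T)$, the function $r$ is within $C\varrho\|r\|_E$ of a constant in $L^6$. Since $6>N+2$, Campanato's theorem gives the first bound. The second follows from the last two inequalities of (2.2), the interpolation inequality being applied to $D_h\mathcal GR$. For the third, apply $\|r\|_E^2\le C\|r\|_{L^6(Q)}\|r\|_{W^{2,1}_6(Q)}$ to $r=D_h\mathcal GR=\mathcal GD_hR$, and note that $\|r\|_{L^6(Q)}\le h\|\partial_t\mathcal GR\|_{L^6(Q)}$. ∎

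Let $0<\varepsilon\le1$ and $\tau=t/\varepsilon^2$. Let $j\ne0$ be an integer and let $G$ vanish near $t=0$. For $h=\pi\varepsilon^2/|j|$ we have $e^{ij\tau}G=D_h(e^{ij\tau}G)+e^{ij\tau}D_hG$. Therefore
$$\|e^{ij\tau}G\|_*\le C\varepsilon\|\mathbb PG\|_{L^6(Q)}+C\varepsilon^2\|G_t\|_{L^6(Q)}.\tag{2.3}$$

We write $O_b(\varepsilon^k)$ for a term bounded by $C\varepsilon^ke^{-d/(2\varepsilon)}$. A remainder $R$ is *negligible* if $\|R\|_*\to0$ as $\varepsilon\to0$. Terms $O(\varepsilon)$ and $O_b(1)$ are negligible. In the fluid equation, so are gradients and terms $O_b(\varepsilon^{-1})$. Indeed, Hardy's inequality bounds the $\mathcal W^-$ norm of the latter by $C\|dR_3\|_{L^6}\le C\varepsilon^{1/6}$.

The main result of this section allows a velocity of size $1/\varepsilon$.

**Proposition 2.2.** *There is $\kappa_1=\kappa_1(\Omega)>0$ with the following property. Let $w=a(t)w_0(x,t)$, where $a\in C_c^\infty(0,T)$ and $w_0$ is smooth, divergence-free and zero on $\Gamma$, with*
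$$w_0(t+\pi\varepsilon^2)=-w_0(t),\qquad(\|a\|_\infty+\varepsilon\|a'\|_\infty)\,\big\||w_0|+d|\nabla w_0|\big\|_\infty\le\kappa_1/\varepsilon.\tag{2.4}$$
*Let $y^a=(n^a,c^a,v^a+w)$ be smooth on $\overline Q$, with $|n^a|+|c^a|+|\nabla c^a|+|v^a|\le K$. Assume that $y^a$ satisfies the divergence and boundary conditions of (2.1), and the evolution equations up to a remainder $R$ vanishing near $t=0$.*

*There is $C_K$, depending only on $\Omega,\mu,K$, such that if $C_K\|R\|_*<\kappa_0$, then the solution $y$ with the same controls and initial value exists on $[0,T]$ and*
$$\|y-y^a\|_{L^\infty(Q)}\le C_K\|R\|_*.$$

*Proof.* Put $\mathbf r=(\rho,\gamma,r)=y-y^a$, $v=v^a+r$ and
$$\mathcal B(w,\mathbf r)=\big(w\cdot\nabla\rho,\ w\cdot\nabla\gamma,\ (w\cdot\nabla)r+(r\cdot\nabla)w\big).$$
Then $\mathbf r=-\mathcal G(\mathcal B(w,\mathbf r)+I+R)$, where
$$
\begin{aligned}
I_1&=\nabla\cdot(\rho v+n^ar+\rho\nabla c^a+n\nabla\gamma),\\
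I_2&=\nabla\cdot(\gamma v+c^ar)+n\gamma+\rho c^a,\\
I_3&=\nabla\cdot(r\otimes v+v^a\otimes r)-\rho e_N-\mu(\rho\nabla c^a+n\nabla\gamma).
\end{aligned}
$$
All norms are taken over an interval $(0,t)$ on which $|\mathbf r|\le\kappa_0$.

Let $\Lambda=\||w_0|+d|\nabla w_0|\|_\infty$. Hardy's inequality and the divergence form of $\mathcal B$ give, respectively,
$$\|\mathcal B(w_0,\mathbf r)\|_{L^6}\le C\Lambda\|\nabla\mathbf r\|_{L^6},\qquad\|\mathcal B(w_0,\mathbf r)\|_{\mathcal W^-}\le C\Lambda\|\mathbf r\|_{L^6}.$$
For $h=\pi\varepsilon^2$, antiperiodicity gives
$$\mathcal B(w,\mathbf r)=D_h\mathcal B(w_0,a\mathbf r)+\mathcal B(w_0,D_h(a\mathbf r)).$$
Moreover $\|D_h(a\mathbf r)\|_{L^6}\le C\varepsilon(\|a\|_\infty+\varepsilon\|a'\|_\infty)\|\mathbf r\|_E$. By Lemma 2.1 and (2.4),
$$\|\mathcal B(w,\mathbf r)\|_*\le C(\Omega)\kappa_1\|\mathbf r\|_E,$$
and this holds separately for each of the three components. We choose $C(\Omega)\kappa_1\le\frac12$.

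The fluxes in $I_1$ and $I_2$ are tangent to $\Gamma$. Estimating $I$ in $L^6(\mathcal W^-)$, we obtain
$$\|\gamma\|_E\le C(\|\mathbf r\|_{L^6}+\|R\|_*),\qquad\|\rho\|_E+\|r\|_E\le C(\|\mathbf r\|_{L^6}+\|\gamma\|_E+\|R\|_*).$$
Thus $\|\mathbf r(t)\|_\infty^6\le C\int_0^t\|\mathbf r\|_\infty^6+C\|R\|_*^6$, and Gronwall's lemma gives the estimate on $(0,t)$. If $C_K\|R\|_*<\kappa_0$, continuity and Lemma A.1 allow us to take $t=T$. ∎

## 3. Reduction of the controls acting on the fluid

Let $\mathcal D=C_c^\infty(\omega_2)^N$ and
$$\mathcal K_0=\{\varphi e:\varphi\in C_c^\infty(\omega_2)\}\ \text{ if }\mu=0,\qquad\mathcal K_0=\{f\in\mathcal D:\nabla\cdot f=0\}\ \text{ if }\mu\neq0.$$
For a convex cone $\mathcal K\subset\mathcal D$, let $\mathcal U(\mathcal K)$ be the class of pairs $(F,b)$ such that $b=0$ and $F$ is a finite sum $\sum a_j(t)^2f_j$, with $a_j\in C_c^\infty(0,T)$ and $f_j\in\mathcal K$. Every test function is a difference of squares of test functions. So any coefficient in $C_c^\infty(0,T)$ is allowed in front of $f$ when $\pm f\in\mathcal K$.

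A class $\mathcal U$ *reduces to* $\mathcal U'$ if the final state of every trajectory with $T\le1$ and $(F,b)\in\mathcal U$ is a limit in $X$ of final states of trajectories with $(F,b)\in\mathcal U'$ and the same $y_0$, $T$ and $g_1$. This relation is transitive.

**Theorem 3.1.** *The class of all pairs $(F,\nabla_\Gamma\beta)$, with $F\in C_c^\infty(\omega_2\times(0,T))^N$ and $\beta\in C_c^\infty(\Sigma)$, reduces to $\mathcal U(\mathcal K_0)$.*

For $f\in\mathcal D+i\mathcal D$ we write $Pf=f+\nabla\theta_f$. A tangent field $\xi$ on $\Gamma$ is extended as a constant along normals and multiplied by a fixed cut-off function equal to $1$ near $\Gamma$. Thus $\xi\cdot\nabla d=0$. For every smooth function $k$, the field
$$\nabla\cdot\big(k(d)(\xi\otimes\nabla d-\nabla d\otimes\xi)\big)=k'(d)\xi+k(d)\xi^\sharp,\qquad\xi^\sharp:=\nabla\cdot(\xi\otimes\nabla d-\nabla d\otimes\xi),\tag{3.1}$$
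is divergence-free. Put $z=d/\varepsilon$ and $\sigma=e^{i\pi/4}$. The next lemma describes the classical Stokes layer and is proved in Appendix B.

**Lemma 3.2.** *Let $f\in\mathcal D+i\mathcal D$ and $V=Pf$. There are smooth divergence-free fields $W^\varepsilon$, linear in $f$ and zero on $\Gamma$, such that*
$$W^\varepsilon=V+\varepsilon\nabla q^\varepsilon+L^\varepsilon+O_{C^2}(\varepsilon^4),\qquad iW^\varepsilon-\varepsilon^2\Delta W^\varepsilon=iV+\nabla\Pi^\varepsilon+O(\varepsilon^4).$$
*Here $q^\varepsilon=\sum_{j\ge1}\varepsilon^{j-1}q_j$ and $L^\varepsilon=\sum_{j\ge0}\varepsilon^jL_j(x,z)$ are finite sums. The $q_j\in C^\infty(\overline\Omega)$ are harmonic. Each $e^{\sigma z}L_j$ is a polynomial in $z$ with smooth coefficients supported near $\Gamma$, and $L_0\cdot\nabla d=0$. For $x\in\Gamma$,*
$$L_0=-e^{-\sigma z}V,\qquad L_1\cdot\nabla d=-\sigma^{-1}e^{-\sigma z}\operatorname{div}_\Gamma V,\qquad\nabla q_1\cdot\nabla d=\sigma^{-1}\operatorname{div}_\Gamma V.\tag{3.2}$$

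*Proof of Theorem 3.1.* Steps 1 to 4 deal with the force, and Steps 5 and 6 with the wall velocity.

Let $\bar y=(\bar n,\bar c,\bar u)$ be a trajectory with controls $(g_1,F,b)$. All our modifications vanish near $t=0$. Starting the clock slightly later, we may therefore assume that $\bar y$ is smooth on $\overline Q$. The concentrations produced by Proposition 2.2 will be uniformly close to $\bar c$, hence positive.

**Step 1.** *An oscillating flow.*

For $\alpha\in\{0,\frac12,1\}$ and $a\in C_c^\infty(0,T)$, set
$$w=\varepsilon^{-\alpha}a\operatorname{Re}(e^{i\tau}W^\varepsilon),\qquad f^\tau=\operatorname{Re}(e^{i\tau}f).$$
The quantity $|W^\varepsilon|+d|\nabla W^\varepsilon|$ is bounded. Hence (2.4) holds for small $\varepsilon$ if $\alpha<1$. It also holds for $\alpha=1$ once $f$ is multiplied by a small constant, *which does not depend on $\bar y$*.

Let $w^o$ and $w^l$ be the parts of $w$ coming from $V+\varepsilon\nabla q^\varepsilon$ and from $L^\varepsilon$. We use the identity $(v\cdot\nabla)v=\operatorname{curl}v\times v+\frac12\nabla|v|^2$, with its usual meaning if $N=2$. Up to negligible terms,
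$$w_t-\Delta w+(w\cdot\nabla)w=F^\varepsilon+H,\tag{3.3}$$
where
$$
\begin{aligned}
F^\varepsilon&=\varepsilon^{-\alpha}\partial_t(af^\tau)+\varepsilon^{-2\alpha}a^2\operatorname{curl}f^\tau\times\operatorname{Re}\big(e^{i\tau}(V+\varepsilon\nabla q^\varepsilon)\big),\\
H&=(w^l\cdot\nabla)w^o+((w^o+w^l)\cdot\nabla)w^l .
\end{aligned}
$$
The force $F^\varepsilon$ is supported in $\omega_2$. Since $V\cdot\nabla d=O(d)$ and $L_0\cdot\nabla d=0$, we have $H=O_b(\varepsilon^{-2\alpha})$.

The interaction with $\bar y$ is
$$\mathcal B(w,\bar y)=\varepsilon^{-\alpha}\operatorname{Re}(e^{i\tau}G^\varepsilon),\qquad G^\varepsilon=\mathcal B(W^\varepsilon,a\bar y).\tag{3.4}$$
As $\bar u$ and $\bar u_t$ are tangent to $\Gamma$, we have $G^\varepsilon=G+O(\varepsilon)+O_b(1)$ with $G=\mathcal B(V,a\bar y)$, and $G^\varepsilon_t$ is bounded.

**Step 2.** *Rules for enlarging a cone.*

By Zorn's lemma, there is a maximal convex cone $\mathcal K$ with $\mathcal K_0\subset\mathcal K\subset\mathcal D$ such that $\mathcal U(\mathcal K)$ reduces to $\mathcal U(\mathcal K_0)$. Define
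$$\mathcal Q(f)=\operatorname{curl}f\times Pf\quad(f\text{ real}),\qquad\mathcal T(f)=\operatorname{Re}(\operatorname{curl}\overline f\times\nabla q_1)\quad(f\text{ complex}).$$
We claim the following.

- (R1) $\mathcal K$ is closed in $\mathcal D$ for the seminorm $\|(0,0,f)\|_{\mathcal W^-}$, which vanishes on gradients.
- (R2) If $\pm f\in\mathcal K$, then $-\mathcal Q(f)\in\mathcal K$.
- (R3) If $\pm f^\tau$ and $\pm\mathcal Q(f^\tau)$ belong to $\mathcal K$ for all $\tau$, then $-\mathcal T(f)\in\mathcal K$.

Rule (R1) follows from Proposition 2.2 with $w=0$ and from maximality.

For $\alpha<1$, both $H$ and (3.4) are negligible, the latter by (2.3). So $\bar y+(0,0,w)$ solves the system with force $F+F^\varepsilon$ up to a negligible remainder, and it equals $\bar y$ at time $T$. By (2.3) we may also discard from $F^\varepsilon$ the terms of size one which carry $e^{\pm2i\tau}$. Up to negligible terms,
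$$
\begin{aligned}
F^\varepsilon&=\partial_t(a\cos\tau)f+\tfrac12a^2\mathcal Q(f)&&(\alpha=0,\ f\text{ real}),\\
F^\varepsilon&=\varepsilon^{-1/2}\partial_t(af^\tau)+\varepsilon^{-1}a^2\mathcal Q(f^\tau)+\tfrac12a^2\mathcal T(f)&&(\alpha=\tfrac12).
\end{aligned}
$$
The fields $f^\tau$ and $\mathcal Q(f^\tau)$ span a finite-dimensional space. Proposition 2.2 thus lets us replace a term $-\frac12a^2\mathcal Q(f)$ or $-\frac12a^2\mathcal T(f)$ of $F$ by a force from $\mathcal U(\mathcal K)$. Doing this one term at a time and using maximality, we get (R2) and (R3).

**Step 3.** *Forces with no resultant and no torque.*

A *rigid field* is an affine field with antisymmetric gradient. Let $\mathcal D_0$ consist of the $f\in\mathcal D$ orthogonal to all rigid fields. We show that $\mathcal D_0\subset\mathcal K$.

Let $\varphi\in C_c^\infty(\omega_2)$ and let $\xi$ be a unit vector with $\xi\cdot e\ne0$. Choose a unit vector $k\perp\xi$ with $e\in\operatorname{span}(\xi,k)$. If $\mu\neq0$, take the divergence-free field
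$$f_\lambda=\lambda^{-1}\nabla\cdot\big(\varphi\sin(\lambda k\cdot x)(\xi\otimes k-k\otimes\xi)\big).$$
If $\mu=0$, take $f_\lambda=(\xi\cdot e)^{-1}\varphi\cos(\lambda k\cdot x)e$, which differs from the former by a gradient plus $O(1/\lambda)$. In both cases $\pm f_\lambda\in\mathcal K_0$ and
$$Pf_\lambda=\varphi\cos(\lambda k\cdot x)\xi+O(1/\lambda)\quad\text{in }L^{12}.$$
Modulo gradients, $\mathcal Q(f_\lambda)=\nabla\cdot(Pf_\lambda\otimes Pf_\lambda)$. Since $k\perp\xi$,
$$\nabla\cdot\big(\varphi^2\cos^2(\lambda k\cdot x)\,\xi\otimes\xi\big)=\cos^2(\lambda k\cdot x)\,\nabla\cdot(\varphi^2\xi\otimes\xi).$$
Letting $\lambda\to\infty$, rules (R1) and (R2) give $-\nabla\cdot(\varphi^2\xi\otimes\xi)\in\mathcal K$. By (R1) this extends to all unit vectors $\xi$.

The sum of these fields over an orthonormal basis is a gradient, so their opposites also belong to $\mathcal K$. Hence $\mathcal K$ contains $\nabla\cdot S$ for every symmetric matrix field $S\in C_c^\infty(\omega_2)$. A field orthogonal to all these forces has zero symmetric gradient, so it is rigid in $\omega_2$. The Hahn–Banach theorem in $L^6(\omega_2)$ and (R1) give $\mathcal D_0\subset\mathcal K$.

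**Step 4.** *Resultant and torque.*

The space $\mathcal D/\mathcal D_0$ is finite-dimensional, and its dual is the space of rigid fields. For a rigid field $\zeta$, integration by parts gives
$$-\int_\Omega\zeta\cdot\mathcal Q(f)=\frac12\int_\Gamma|\nabla_\Gamma\theta_f|^2\,\zeta\cdot\nu.\tag{3.5}$$
Suppose this is nonnegative for all $f\in\mathcal D_0$. By Lemma A.3(iii), we may replace $\theta_f$ by any smooth $\theta$ with $\int_\Gamma\theta\nu=0$. Every open subset of $\Gamma$ supports such a $\theta$ with $\nabla_\Gamma\theta\not\equiv0$. Hence $\zeta\cdot\nu\ge0$, and then $\zeta\cdot\nu=0$ because its integral vanishes. Conversely, (3.5) vanishes for all $f$ if $\zeta$ is tangent to $\Gamma$.

By (R1), (R2) and the bipolar theorem, $\mathcal K$ contains every $f\in\mathcal D$ orthogonal to the tangent rigid fields. In particular it contains $\pm\mathcal Q(\mathcal D)$, and (R3) applies to every $f\in\mathcal D_0+i\mathcal D_0$.

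Suppose that $\mathcal K\ne\mathcal D$. Then some rigid field $\zeta\neq0$ is nonnegative on $\mathcal K$, and it must be tangent to $\Gamma$. Its flow preserves $\Omega$ and fixes the barycentre. In suitable orthonormal coordinates centred there, and after normalization, $\zeta\cdot\nabla=x_1\partial_2-x_2\partial_1$. Since $q_1$ is harmonic,
$$\operatorname{curl}\overline V\times\nabla q_1=\nabla\cdot(\overline V\otimes\nabla q_1+\nabla q_1\otimes\overline V)-\nabla(\overline V\cdot\nabla q_1).$$
Using (3.2), we find
$$\int_\Omega\zeta\cdot\mathcal T(f)=\operatorname{Re}\int_\Gamma(\zeta\cdot\overline V)\,\partial_\nu q_1=-\operatorname{Re}\Big(\sigma^{-1}\int_\Gamma(\zeta\cdot\nabla_\Gamma\overline{\theta_f})\,\Delta_\Gamma\theta_f\Big).$$
Take $\theta=(x_1\pm ix_2)^2$. Then $\int_\Gamma\theta\nu=\int_\Omega\nabla\theta=0$ and $\zeta\cdot\nabla\theta=\pm2i\theta$. With $\theta$ in place of $\theta_f$, the right-hand side equals $\mp\sqrt2\int_\Gamma|\nabla_\Gamma\theta|^2\neq0$. By Lemma A.3(iii) and (R3), $\zeta$ takes both signs on $\mathcal K$, a contradiction.

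Thus $\mathcal K=\mathcal D$. Every smooth $F$ is a limit of finite sums $\sum a_j^2f_j$. By Proposition 2.2 with $w=0$, the class of all pairs $(F,0)$ reduces to $\mathcal U(\mathcal K_0)$.

**Step 5.** *Steady streaming.*

Let $\alpha=1$, and let $f$ be real and small enough for (2.4). Set $\Psi(\tau,z)=\operatorname{Re}(e^{i\tau}(1-e^{-\sigma z}))$. Since $\nabla\cdot V=0$, we have $V\cdot\nabla d=-d\operatorname{div}_\Gamma V+O(d^2)$. Together with (3.2), this gives near $\Gamma$
$$w\cdot\nabla d=-a\operatorname{div}_\Gamma V\int_0^z\Psi+O(\varepsilon(1+z^2)).$$
Also $w^l=\varepsilon^{-1}a(\Psi-\cos\tau)V+O_b(1)$. Inserting the expansions into $H$ yields
$$H=\varepsilon^{-2}a^2\big(k_1\xi_1+k_2\xi_2+k_1\chi\nabla d\big)+O_b(\varepsilon^{-1}).\tag{3.6}$$
Here $\chi$ extends the normal component of $(V\cdot\nabla)V$, and
$$k_1=\Psi^2-\cos^2\tau,\quad k_2=-\Psi_z\int_0^z\Psi,\quad\xi_1=\tfrac12\nabla_\Gamma|V|^2,\quad\xi_2=V\operatorname{div}_\Gamma V.$$
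The normal term in (3.6) is the gradient of $-\varepsilon^{-1}a^2\chi\int_z^\infty k_1$, up to $O_b(\varepsilon^{-1})$.

The $k_j$ contain only the frequencies $0,\pm2$ in $\tau$. Their means are
$$\langle k_1\rangle=\tfrac12e^{-\sqrt2z}-\operatorname{Re}e^{-\sigma z},\qquad\langle k_2\rangle=-\tfrac12\operatorname{Re}\Big[\overline\sigma e^{-\overline\sigma z}\Big(z-\frac{1-e^{-\sigma z}}\sigma\Big)\Big],$$
so that
$$\int_0^\infty z\langle k_1\rangle\,dz=\tfrac14,\qquad\int_0^\infty z\langle k_2\rangle\,dz=-\tfrac12\operatorname{Re}\big(-1+\tfrac32i\big)=\tfrac12.\tag{3.7}$$
Let $\ell_j(\tau,z)$ be the periodic, exponentially decaying solution of $(\partial_\tau-\partial_z^2)\ell_j=-k_j$ whose oscillating part vanishes at $z=0$. Its mean satisfies $\langle\ell_j\rangle''=\langle k_j\rangle$. By (3.7), $\ell_1(\tau,0)=\frac14$ and $\ell_2(\tau,0)=\frac12$. Put
$$K_j=-\int_z^\infty\ell_j,\qquad\ell=a^2\sum_{j=1,2}(\ell_j\xi_j+\varepsilon K_j\xi_j^\sharp).$$
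The field $\ell$ is divergence-free by (3.1).

Fix $\eta>0$. Choose $Z_0\in C_c^\infty(Q)^{N+2}$, with divergence-free velocity component, such that $\|Z_0-\mathbb PG\|_{L^6(Q)}\le\eta$. Subtracting from $\xi_j^\sharp$ a compactly supported divergence-free field, we get a divergence-free $\psi_j$ with $\psi_j=\xi_j^\sharp$ on $\Gamma$ and $\|P\psi_j\|_{L^6}\le\eta$. Define
$$y^a=\bar y+(0,0,w+\ell)+\varepsilon Z,\qquad Z=-\sin\tau\,Z_0-a^2\sum_jK_j(\tau,0)(0,0,\psi_j).\tag{3.8}$$
The Neumann conditions hold. The velocity is divergence-free, and its boundary value is exactly $b+a^2\mathcal S(V)$, where
$$\mathcal S(V)=\tfrac14\xi_1+\tfrac12\xi_2=\tfrac12\operatorname{div}_\Gamma(V\otimes V)-\tfrac18\nabla_\Gamma|V|^2.\tag{3.9}$$
The divergence in (3.9) is the covariant one, and we used that $V|_\Gamma$ is a gradient.

With the force $F+F^\varepsilon$, the remainder of $y^a$ consists of the negligible terms in (3.3) and of the following.

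1. The sum $H+\ell_t-\Delta\ell$. It is a gradient plus $O_b(\varepsilon^{-1})$.
2. The convective terms containing $\ell$. Each part of the velocity is $O(\varepsilon^{-1})$ with normal component $O(1+z)$, while $\ell=O_b(1)$ and $\ell\cdot\nabla d=O_b(\varepsilon)$. So these terms are $O_b(\varepsilon^{-1})$ in the fluid equation and $O_b(1)$ in the others.
3. The sum $\mathcal B(w,\bar y)+\varepsilon^{-1}\partial_\tau Z$, which equals
$$\varepsilon^{-1}\operatorname{Re}\big(e^{i\tau}(G^\varepsilon-Z_0)\big)-\varepsilon^{-1}a^2\sum_j\partial_\tau K_j(\tau,0)(0,0,\psi_j).$$
By (2.3), its norm $\|\cdot\|_*$ is at most $C\eta+o(1)$, with $C$ independent of $\eta$.
4. The term $\varepsilon\mathcal B(w,Z)$. It equals $a\,\mathcal B(V,\cos\tau\,Z)$, up to $O(\varepsilon)$ and layer terms as in item 2. Since $\cos\tau\,Z$ is a trigonometric polynomial in $\tau$ with zero mean, it is negligible by (2.3).
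5. The other terms containing $\varepsilon Z$. They are $O(\varepsilon)$.

Hence $\limsup_{\varepsilon\to0}\|R\|_*\le C\eta$. For small $\varepsilon$, the bound $K$ of Proposition 2.2 does not depend on $\eta$, and $y^a(T)=\bar y(T)$. We conclude that $\bar y(T)$ is a limit of final states of trajectories with wall velocity $b+a^2\mathcal S(V)$.

This remains true for every real $f$. Indeed, $f/\sqrt J$ is small enough for a large integer $J$, whatever the trajectory, and $\mathcal S(V/\sqrt J)=\mathcal S(V)/J$. We apply the result $J$ times, each time to the smooth trajectory just obtained.

**Step 6.** *Removal of the wall velocity.*

Let $\beta_0\in C^\infty(\Gamma)$. Choose a smooth $\varrho>0$ on $\Gamma$ with $\varrho^2=\mathrm{const}-\frac8{5-N}\beta_0$. Consider the $2N$ functions $\theta=\lambda^{-1}\varrho\cos(\lambda x_k)$ and $\theta=\lambda^{-1}\varrho\sin(\lambda x_k)$, $1\le k\le N$. With $I_\Gamma$ the identity of the tangent space,
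$$\sum\nabla_\Gamma\theta\otimes\nabla_\Gamma\theta=\varrho^2I_\Gamma+N\lambda^{-2}\nabla_\Gamma\varrho\otimes\nabla_\Gamma\varrho.$$
By (3.9), as $\lambda\to\infty$,
$$\sum\mathcal S(\nabla_\Gamma\theta)\longrightarrow\Big(\frac12-\frac{N-1}8\Big)\nabla_\Gamma\varrho^2=-\nabla_\Gamma\beta_0\quad\text{in }C^\infty(\Gamma).$$
By Lemma A.3(ii), each $\theta$ can be approximated by traces $\theta_f$. Moreover, $\beta$ is a limit of finite sums of products $a(t)^2\beta_0(x)$. So $b=\nabla_\Gamma\beta$ is a limit in $C_c^\infty(\Sigma)$ of finite sums $b'=-\sum a_j^2\mathcal S(Pf_j)$.

Put $\xi=b'-b$ and add to $\bar u$ the field $\xi+d\,\xi^\sharp$, which is small and divergence-free by (3.1). Proposition 2.2 with $w=0$ lets us replace $b$ by $b'$. Step 5 then removes the terms of $b'$ one by one, and Step 4 finishes the proof. ∎

## 4. Controllability for the transport system

Over a short time, and with large controls, (2.1) is governed by the following system, posed for $s\in[0,1]$:
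$$
\left|\begin{array}{l}
\bar n_s+\nabla\cdot(\bar n(Y+\nabla\phi))=0,\\
\bar c_s+Y\cdot\nabla\bar c=h,\\
m_s+(Y\cdot\nabla)m+\sum_jm_j\nabla Y_j=f,\\
(\bar n,\bar c,m)(0)=(n_0,c_0,u_0).
\end{array}\right.\tag{4.1}
$$
Here $Y=Pf_0$. The controls are $f_0,f\in C_c^\infty(\omega_2\times(0,1))^N$ and $\phi,h\in C_c^\infty(\omega_1\times(0,1))$, with $\phi\ge0$.

We call a state *regular* if it is the final state of a trajectory. Such a state is smooth and satisfies the boundary conditions of (1.1). Its density is positive on $\overline\Omega$ if $M>0$.

We first show that nonnegative waves of chemical produce any flux of cells in $\omega_1$.

**Lemma 4.1.** *Let $n_0$ be smooth and $J\in C_c^\infty(\omega_1)^N$, with $n_0$ and $n_0-\nabla\cdot J$ positive on $\overline\Omega$. For every $\eta>0$ there is a nonnegative $\phi\in C_c^\infty(\omega_1\times(0,1))$ such that the solution of $n_s+\nabla\cdot(n\nabla\phi)=0$, $n(0)=n_0$, satisfies*
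$$\|n(1)-n_0+\nabla\cdot J\|_\infty+\Big\|\int_0^1n\nabla\phi\,ds-J\Big\|_\infty\le\eta.$$

*Proof.* We begin by imitating a drift $\frac12a^2k$, where $k$ is a unit vector and $0\le a\in C_c^\infty(\omega_1\times(0,1))$. Take
$$\phi=\lambda^{-1}a(1+\cos\vartheta),\qquad\vartheta=\lambda^2k\cdot x-\lambda^4s,\qquad n^a=\sum_{j=0}^5\lambda^{-j}\varrho_j(x,s,\vartheta),$$
with $\varrho_j$ periodic in $\vartheta$. Then $n^a\nabla\phi=\sum_j\lambda^{-j}J_j$, where
$$J_j=-\varrho_{j+1}a\sin\vartheta\,k+\varrho_{j-1}(1+\cos\vartheta)\nabla a.$$
The function $n^a$ solves the equation up to $O(\lambda^{-2})$ provided that
$$\partial_\vartheta(\varrho_{j+4}-k\cdot J_{j+2})=\partial_s\varrho_j+\nabla_x\cdot J_j,\qquad-4\le j\le1.$$
The first three equations hold if $\varrho_0$ is independent of $\vartheta$ and, for some $\psi(x,s)$,
$$\varrho_1=\psi-\varrho_0a\sin\vartheta,\qquad\varrho_2=-\psi a\sin\vartheta-\tfrac12\varrho_0a^2\cos2\vartheta.$$
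The last three determine $\varrho_3,\varrho_4,\varrho_5$ with zero mean in $\vartheta$, provided that their right-hand sides have zero mean. This is automatic for $j=-1$. For $j=0,1$ it reads
$$\partial_s\varrho_0+\nabla\cdot(\tfrac12a^2\varrho_0k)=0,\qquad\partial_s\psi+\nabla\cdot(\tfrac12a^2\psi k+\varrho_0\nabla a)=0.$$
We solve these with $\varrho_0(0)=n_0$ and $\psi(0)=0$.

Along the characteristics of $\nabla\phi$, the derivative of $\log(n^a/n)$ is $O(\lambda^{-2})$. Hence $n=n^a+O(\lambda^{-2})$ and $n\nabla\phi=\lambda J_{-1}+J_0+O(\lambda^{-1})$. Integrating the oscillating terms by parts in $s$, we obtain, uniformly as $\lambda\to\infty$,
$$n\to\varrho_0,\qquad\int_0^1n\nabla\phi\,ds\to\int_0^1\tfrac12a^2\varrho_0k\,ds.$$

Now write $J=\sum_i\beta_i^2k_i$, with $k_i$ unit vectors and $0\le\beta_i\in C_c^\infty(\omega_1)$. This is possible because a test function $\varphi$ equals $(\chi\sqrt{C+\varphi})^2-(\chi\sqrt C)^2$ for a cut-off $\chi$ and a large $C$. Dividing the terms by a large integer and repeating them cyclically, we make all the functions $n_0-\nabla\cdot\sum_{i\le l}\beta_i^2k_i$ positive.

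On consecutive time intervals, prescribe the fluxes $\zeta_i(s)^2\beta_i^2k_i$, where the $\zeta_i\ge0$ are test functions with $\int\zeta_i^2=1$. The corresponding density $\varrho$ is positive and ends at $n_0-\nabla\cdot J$. The total flux is $J$, and the drifts are $\frac12a_i^2k_i$ with $a_i=\zeta_i\beta_i\sqrt{2/\varrho}$.

For fixed drifts, the final density and the total flux depend continuously on the initial density in the uniform norm. We may therefore replace these drifts by gradients, from the first to the last, with an arbitrarily small error. ∎

**Proposition 4.2.** *Let $y_0$ be regular. Let $y_1=(n_1,c_1,u_1)\in X_M$ satisfy $y_1-y_0\in C_c^\infty(\Omega)^{N+2}$, and $n_1>0$ if $M>0$. For every $\eta>0$ there are controls in (4.1) such that $\bar c>0$ and*
$$\|\bar n(1)-n_1\|_\infty\le\eta,\qquad\bar c(1)=c_1,\qquad m(1)=u_1.$$

*Proof.* The flows of the fields $Pf$, $f\in\mathcal D$, generate a group of volume-preserving diffeomorphisms of $\overline\Omega$. By Lemma A.3(i) and the inverse function theorem, its orbits in $\Omega$ are open. So it is transitive on $\Omega$. For $i=1,2$, each point therefore has a neighbourhood $O$ which some element $\Phi$ of the group maps into $\omega_i$.

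When $\phi,h,f$ vanish, (4.1) transports $\bar n$ and $\bar c$ as functions and $m$ as a one-form. Thus $\Phi$ followed by $\Phi^{-1}$ has no effect. Between the two we may set $Y=0$ and use $h$, $f$ or $\phi$. The first two add to $\bar c$ or $m$ any element of $C_c^\infty(O)$. The third adds to $\bar n$, approximately, any element of $C_c^\infty(O)$ with zero integral which keeps $\bar n$ positive. This follows from Lemma 4.1, since a test function with zero integral on a connected open set is the divergence of a test field.

Write $n_1-n_0=\nabla\cdot J$ with $J\in C_c^\infty(\Omega)^N$, and split $J$, $c_1-c_0$ and $u_1-u_0$ by a partition of unity. Adding the pieces one after another keeps $\bar c$ positive. For $\bar n$ we divide the pieces and repeat them cyclically, as in Lemma 4.1. ∎

We now return to the parabolic system.

**Proposition 4.3.** *Let $y_0$ be regular and let $(\bar n,\bar c,m)$ solve (4.1) with $\bar c>0$. Assume that either*

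(i) *$\nabla\cdot m(1)=0$, or*

(ii) *$\mu\ne0$, $f_0=0$ and $f=\mu\bar n\nabla\phi$.*

*For small $\delta$ there is a trajectory of (2.1) on $[0,\delta]$, issued from $y_0$, whose final state tends to $(\bar n,\bar c,Pm)(1)$ in $X$ as $\delta\to0$. In case (i), $b=\nabla_\Gamma\beta$ with $\beta\in C_c^\infty(\Sigma)$. In case (ii), $F=0$ and $b=0$.*

*Proof.* All functions of $s$ are evaluated at $s=t/\delta$.

**Step 1.** *Choice of the controls.*

Put $\bar v=Pm$ and $U=\delta^{-1}Y+\bar v$. The operator in the third equation of (4.1) maps gradients to gradients. Hence, modulo a gradient,
$$U_t+(U\cdot\nabla)U-\Delta U=F_\delta+(\bar v\cdot\nabla)\bar v-\Delta\bar v,$$
where
$$F_\delta=\delta^{-2}(\partial_sf_0+\operatorname{curl}f_0\times Y)+\delta^{-1}(f+\operatorname{curl}f_0\times\bar v-\Delta f_0).$$
In case (i), take $F=F_\delta-\mu\delta^{-1}n\nabla\phi$ and $b=U|_\Gamma$. Since $Y$ is tangent to $\Gamma$ and $u_0=0$ on $\Gamma$, the field $m$ vanishes on $\Gamma$. So $b$ is a tangential gradient. Its potential can be taken to vanish near $s=0$ and $s=1$, where $Y=0$ and $Pm=m$.

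In both cases we set
$$c=\tilde c+\delta^{-1}\phi,\qquad g_1=\delta^{-1}h+\delta^{-1}(\partial_t+u\cdot\nabla-\Delta+n)\phi,$$
so that $\tilde c_t+u\cdot\nabla\tilde c-\Delta\tilde c=-n\tilde c+\delta^{-1}h$. We solve the system for $(n,\tilde c,u)$ by Lemma A.1. Its solution is smooth, so these formulas define smooth controls with the required supports.

Let $\psi$ be a smooth extension of $\partial_\nu\bar c$ supported near $\Gamma$, and put $c^\delta=\bar c+d\,e^{-d/\sqrt\delta}\psi$. Then $\partial_\nu c^\delta=0$, $c^\delta=\bar c+O(\sqrt\delta)$ and $|\nabla c^\delta|\le C$. We take $\psi=0$ at $s=0$. Since $Y\cdot\nabla d=O(d)$,
$$(\partial_t+\delta^{-1}Y\cdot\nabla-\Delta)c^\delta=\delta^{-1}h+O(\delta^{-1/2}).$$
Define $\rho=n-\bar n$, $\gamma=\tilde c-c^\delta$ and $r=u-U$. These vanish at $t=0$. We work on the largest initial subinterval of $[0,\delta]$ on which
$$\|\rho\|_4\le1,\qquad\|\gamma\|_\infty\le\kappa_0,\qquad\|r\|_4\le1.\tag{4.2}$$

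**Step 2.** *Estimate of $\gamma$.*

We have $\partial_\nu\gamma=0$ and $\gamma_t+u\cdot\nabla\gamma-\Delta\gamma=R_1+R_2$. Here $|R_1|\le C\delta^{-1/2}$, and $R_2=-(\bar v+r)\cdot\nabla c^\delta-n\tilde c$ is bounded in $L^4(\Omega)$.

The field $u$ is divergence-free and tangent to $\Gamma$, so it does not appear in the $L^q$ energy identities. By Nash's argument [16], the evolution operator over a time $t\le1$ maps $L^4$ to $L^\infty$ with norm at most $Ct^{-3/8}$, independently of $u$. With the maximum principle, this gives
$$\|\gamma\|_\infty\le C\delta^{1/2}+C\delta^{5/8}\le C\sqrt\delta.\tag{4.3}$$

**Step 3.** *Estimate of $\rho$.*

The flux $j=\nabla n-n\nabla\tilde c$ is tangent to $\Gamma$, and
$$\rho_t+u\cdot\nabla\rho=\nabla\cdot j-\delta^{-1}\nabla\cdot(\rho\nabla\phi)-(\bar v+r)\cdot\nabla\bar n,\qquad|j-\nabla\rho|\le C(1+|\rho|)(1+|\nabla\gamma|).$$
Let $\mathcal I_1=\int\rho^2|\nabla\rho|^2$ and $\mathcal I_2=\int(1+\rho^4)|\nabla\gamma|^2$. Multiplying by $4\rho^3$ gives
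$$\frac d{dt}\int\rho^4+6\mathcal I_1\le C\mathcal I_2+C\delta^{-1}\int\rho^4+C.\tag{4.4}$$
Next,
$$
\begin{aligned}
\frac d{dt}\int\gamma^2(1+\rho^4)+2\mathcal I_2={}&-8\int\gamma\rho^3\nabla\rho\cdot\nabla\gamma-\int\nabla(4\gamma^2\rho^3)\cdot j+2\int\gamma(1+\rho^4)(R_1+R_2)\\
&-4\int\gamma^2\rho^3\big(\delta^{-1}\nabla\cdot(\rho\nabla\phi)+(\bar v+r)\cdot\nabla\bar n\big).
\end{aligned}
$$
We use (4.2) and (4.3). The first two terms on the right are at most $C\sqrt\delta(\mathcal I_1+\mathcal I_2+1)$. The third is at most $C+C\sqrt\delta\,\mathcal I_1$, because $\|\rho^4\|_{4/3}\le C\|\rho^2\|_{H^1}^2$. The last is at most $C\mathcal I_1^{1/2}+C$.

Let $\mathcal E=\int\rho^4+L\int\gamma^2(1+\rho^4)$. For $L$ large and then $\delta$ small, (4.4) gives $\mathcal E'+\mathcal I_2\le C\delta^{-1}\mathcal E+C$. Therefore
$$\|\rho\|_4^4+\int\mathcal I_2\,dt\le C\delta,\qquad\iint|n\nabla\tilde c|^2\le C\delta.\tag{4.5}$$

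**Step 4.** *Estimate of $r$.*

In case (i), $r=0$ on $\Gamma$ and
$$r_t+(u\cdot\nabla)r+(r\cdot\nabla)U-\Delta r+\nabla\pi=R_3,$$
with $\|U\|_{C^1}\le C/\delta$ and, by (4.5), $\iint|R_3|^2\le C\delta$. The energy estimate gives $\sup\|r\|_2^2+\int\|\nabla r\|_2^2\,dt\le C\delta^2$. Multiplying by $Ar$ gives
$$\frac d{dt}\|\nabla r\|_2^2\le C\delta^{-2}\|\nabla r\|_2^2+C\|\nabla r\|_2^6+C\|R_3\|_2^2.$$
Thus $\|\nabla r\|_2^2\le C+C\int\|\nabla r\|_2^6\,dt$, and $\|\nabla r\|_2$ stays bounded if $\delta$ is small. By interpolation, $\|r\|_4\le C\delta^{1/4}$.

In case (ii), we use Duhamel's formula:
$$u(t)=e^{-tA}u_0+\int_0^te^{-(t-t')A}P\big[\delta^{-1}f+\mu\delta^{-1}\rho\nabla\phi+\mu n\nabla\tilde c+ne_N-\nabla\cdot(u\otimes u)\big]dt'.$$
By strong continuity of the semigroup, the terms with $u_0$ and $f$ add up to $Pm+o(1)$ in $L^4$, uniformly in $t$. The others are $O(\delta^{1/8})$ by (4.2), (4.5) and (A.1).

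In both cases, the three quantities in (4.2) tend to zero with $\delta$. By Lemma A.1, the solution exists and satisfies (4.2) on all of $[0,\delta]$. Finally, $c\ge\tilde c>0$, and $c=\tilde c$ at $t=\delta$. ∎

## 5. Global controllability to trajectories

For $y_0,y_1\in X_M$, write $y_0\rightsquigarrow y_1$ if there are trajectories of (1.1) issued from $y_0$, of arbitrarily short duration, which end arbitrarily close to $y_1$. When $\mu\neq0$ we require $g_2=0$. The relation is closed in $y_1$. It is transitive by continuous dependence on the initial state.

**Lemma 5.1.** *Let $\mu\ne0$ and $M>0$. The final state of a trajectory $\bar y$ of duration $T\le1$ with $(F,b)\in\mathcal U(\mathcal K_0)$ is a limit of final states of trajectories of (1.1) with the same initial state, $g_2=0$ and duration less than $2T$.*

*Proof.* Let $y=(n,c,u)$ be regular. Let $h_0\in C_c^\infty(\omega_1)$ satisfy $c+h_0>0$, and let $f_1\in\mathcal K_0$. Lemma 4.1 with $J=f_1/\mu$ and Proposition 4.3(ii) give
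$$y\rightsquigarrow y+(0,h_0,f_1).\tag{5.1}$$

Let $t_k=kT/l$, and put $\Theta(t)=\int_{t_k}^t(0,g_1,F)\,dt'$ on $[t_k,t_{k+1})$. Between the $t_k$, the function $\bar y-\Theta$ solves the uncontrolled system up to a remainder $O(1/l)$. At $t_k$ it jumps by $\Theta(t_k^-)$.

Consider the exact uncontrolled solution with the same jumps. Its difference with $\bar y-\Theta$ is continuous in time and lies in $W^{2,1}_6$. The proof of Proposition 2.2 with $w=0$ therefore applies. For large $l$, this solution exists on $[0,T]$ and is uniformly within $O(1/l)$ of $\bar y$.

The state just before each jump is regular. By (5.1) and continuous dependence, we can replace the jumps by short controlled trajectories, starting with the last one. ∎

*Proof of Theorem 1.2, with $g_2=0$ if $\mu\neq0$.* Let $y_0$ be regular and let $y_1$ be as in Proposition 4.2. We apply Propositions 4.2 and 4.3(i), then Theorem 3.1, and then Lemma 5.1 if $\mu\neq0$. This gives $y_0\rightsquigarrow y_1$. By density, the same holds for every $y_1\in X_M$ such that $c_1-c_0$ has compact support in $\Omega$.

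Next let $y_1\in X_M$ satisfy $\|c_1-c_0\|_\infty\le\kappa_0$. Take cut-off functions $0\le\chi_k\le1$ with compact support in $\Omega$ and tending to $1$ pointwise. Then
$$y_0\rightsquigarrow(n_1,\ c_0+\chi_k(c_1-c_0),\ u_1).$$
We let these states evolve freely for a short time. Lemma A.2 gives $y_0\rightsquigarrow y_1$.

Any state of $X_M$ becomes regular after an arbitrarily short free evolution. Hence $y_0\rightsquigarrow y_1$ whenever $y_0,y_1\in X_M$ and $\|c_1-c_0\|_\infty\le\kappa_0/2$. Since $X_M$ is convex and $\kappa_0$ depends only on $\Omega$, transitivity gives
$$y_0\rightsquigarrow y_1\qquad\text{for all }y_0,y_1\in X_M.$$

To arrive at the prescribed time $T$, choose $t_*>0$ and a neighbourhood of $y_1$ from which uncontrolled solutions stay $\eta$-close to $y_1$ during a time $t_*$. Steer into this neighbourhood in less than the remaining time, then wait for $t_*$ or until $T$. Finitely many repetitions suffice.

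Finally, an admissible target is a limit of elements of $X_M$. An admissible initial state enters $X_M$ after a short use of a control $g_1\ge0$, $g_1\not\equiv0$. ∎

The last ingredient is the local result.

**Theorem 5.2** (Chaves-Silva and Guerrero [4, Theorem 1.2 and Section 4] for $\mu=0$). *Under the assumptions of Theorem 1.1, its conclusion holds if $(n_0-M,c_0-M_0,u_0)$ is small enough in $H^1\times H^2\times H_0^1$ and $\partial_\nu c_0=0$. If $N=2$, one can take $g_2=0$.*

The sign of $c$ and the case $\mu\ne0$ are not stated in [4], so we explain why they follow. The solution is obtained there by an inverse mapping theorem, from the linear result [4, Proposition 3.4]. That proposition provides $g_1\in L^2(H^1)$, so this norm can be included in the solution space. Then $c-M_0e^{-Mt}$ is small in $L^2(H^3)\cap H^1(H^1)\subset C(\overline Q)$, and $c>0$. The maximum principle gives $n\geq0$.

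If $\mu\neq0$, the term $\mu M\nabla c$ is absorbed by the pressure, so the linearized system is unchanged. The only new term is $\mu(n-M)\nabla c$. In the notation of [4], the solution space controls
$$e^{-5s\widehat\beta/4}\widehat\gamma^{13/4}(n-M)\ \text{ in }L^\infty(H^1),\qquad e^{-5s\widehat\beta/4}\widehat\gamma^{-1/4}\nabla c\ \text{ in }L^2(H^2).$$
Hence it controls $e^{-5s\widehat\beta/2}\widehat\gamma^{-5/2}(n-M)\nabla c$ in $L^2(Q)$, which is the norm required for the fluid equation.

*Proof of Theorems 1.1 and 1.3(a).* Use Theorem 1.2 on $[0,T/4]$ with target $(M,M_0e^{-MT/4},0)$, and no control on $[T/4,T/2]$. By Lemma A.1, $y(T/2)$ can be made arbitrarily close to $(M,M_0e^{-MT/2},0)$ in $C^2(\overline\Omega)$. Apply Theorem 5.2 on $[T/2,T]$, with the original sets $\omega_i$. If $\mu\ne0$ and $N=2$, no stage uses $g_2$. ∎

*Proof of Theorem 1.3(b).* We have $\|n(t)\|_1=M|\Omega|$. In dimension two, the Gagliardo–Nirenberg inequality gives $\|e^{-tA}v\|_\infty\le Ct^{-3/4}\|v\|_{4/3}$. By duality, $\|e^{-tA}Pf\|_4\le Ct^{-3/4}\|f\|_1$. Duhamel's formula and (A.1) then give
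$$\|u(t)-e^{-tA}u_0\|_4\le Ct^{1/4}\Big(M+\sup_{[0,t]}\|u\|_4^2\Big).$$
A continuity argument yields $\|u(t)-u_0\|_4\le\frac12\|u_0\|_4$ for $t\le T_*(\Omega,M,u_0)$. ∎

## Appendix A. Some technical results

We use the standard estimates, for $t\le1$ and $q\le q'$,
$$\|S(t)v\|_{q'}+t^{1/2}\|\nabla S(t)v\|_{q'}\le Ct^{-\frac N2(\frac1q-\frac1{q'})}\|v\|_q,\tag{A.1}$$
and their duals for $S(t)\nabla\cdot$. Here $S$ is the Neumann heat semigroup, with $1\le q\le q'\le\infty$ [24, Lemma 1.3], or the Stokes semigroup, with $1<q\le q'<\infty$ [11].

**Lemma A.1.** *There is $\kappa_0=\kappa_0(\Omega)\in(0,1)$ with the following property. Let $B_R$ be the set of states of norm at most $R$ in $X$ whose second component is uniformly within $2\kappa_0$ of a function of $C^1$ norm at most $R$. For given controls, (2.1) has a solution, continuous with values in $X$, for every datum in $B_R$. Its existence time is uniform in the datum and in the initial time, and it depends Lipschitz continuously on the datum.*

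*In particular, a solution can be continued as long as it stays in some $B_R$, and it depends continuously on its initial state on compact intervals of existence. After the initial time it is smooth, and the dependence is continuous in every $C^k(\overline\Omega)$. The mass and the sign of $n$ are preserved, and a nonzero $n_0\ge0$ becomes positive at once.*

*The same holds after adding terms $\nabla\cdot(n\nabla\phi)$ and $\mu n\nabla\phi$ to the first and third equations, for a given test function $\phi$.*

*Proof.* We lift $b$ by (3.1), which adds linear terms and sources with smooth coefficients. We then solve Duhamel's equations by contraction. Put $[c]=\sup t^{1/2}\|\nabla c(t)\|_\infty$. For data in $B_R$,
$$t^{1/2}\|\nabla e^{t\Delta}c_0\|_\infty\le C_1\kappa_0+CRt^{1/8}.$$
Consider the set where $\sup\|y\|_X\le C(R+1)$ and $[c]\le2C_1\kappa_0$, with the norm
$$\sup(\|n\|_4+\|u\|_4)+L(\sup\|c\|_\infty+[c]).$$
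Estimate $nu$ and $u\otimes u$ in $L^2$, and $nc$, $u\cdot\nabla c$ and $n\nabla c$ in $L^4$. By (A.1), all Duhamel terms and their Lipschitz constants are $O(T^{1/8})$, except the chemotactic one. For that term,
$$\Big\|\int_0^te^{(t-t')\Delta}\nabla\cdot(n\nabla c)\,dt'\Big\|_4\le C\int_0^t(t-t')^{-1/2}\|n\|_4\|\nabla c\|_\infty\,dt'\le C_2[c]\sup\|n\|_4.\tag{A.2}$$
The constants $C_1,C_2$ depend only on $\Omega$. We choose $2C_1C_2\kappa_0\le\frac14$, then $L$ large in terms of $R$, and then $T$ small. The map is a contraction.

For $t>0$, $\nabla c$ is bounded and $n,u\in L^4$ with $4>N$. The usual parabolic bootstrap gives smoothness with locally uniform bounds, and interpolation gives continuity in $C^k$. The statements on $n$ follow from the divergence form of its equation, the maximum principle and Hopf's lemma, after approximating the data. ∎

**Lemma A.2.** *Let $y_*=(n_*,c_*,u_*)\in X$. Let $c^k$ be continuous, with $c^k\to c_*$ almost everywhere and $\|c^k-c_*\|_\infty\le\kappa_0$. The uncontrolled solutions $y^k$ issued from $(n_*,c^k,u_*)$ exist on a common interval, and*
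$$\lim_{t\to0}\limsup_{k\to\infty}\|y^k(t)-y_*\|_X=0.$$

*Proof.* The data lie in one set $B_R$. By the previous proof and (A.2), the distance in $X$ from $y^k(t)$ to $(e^{t\Delta}n_*,e^{t\Delta}c^k,e^{-tA}u_*)$ is at most
$$Ct^{1/8}+C\int_0^t(t-t')^{-1/2}\|\nabla e^{t'\Delta}c^k\|_\infty\,dt'.$$
For $t'>0$, $e^{t'\Delta}c^k\to e^{t'\Delta}c_*$ in $C^1(\overline\Omega)$. By dominated convergence, we may replace $c^k$ by $c_*$ in the limit. Since $C^1$ is dense in $C(\overline\Omega)$, we have $t^{1/2}\|\nabla e^{t\Delta}c_*\|_\infty\to0$ as $t\to0$. The result follows. ∎

**Lemma A.3.** *Write $Pf=f+\nabla\theta_f$, where $\theta_f$ may be changed by a constant.*

(i) *For each $x\in\Omega$, $\{Pf(x):f\in\mathcal D\}=\mathbb R^N$.*

(ii) *The traces of $\theta_f$, $f\in\mathcal D$, are dense in $C^\infty(\Gamma)$.*

(iii) *The closure of the traces of $\theta_f$, $f\in\mathcal D_0$, contains every $\theta\in C^\infty(\Gamma)$ with $\int_\Gamma\theta\nu=0$.*

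*Proof.* We have $-\Delta\theta_f=\nabla\cdot f$ and $\partial_\nu\theta_f=0$. Let $\lambda$ be a distribution on $\Gamma$ which annihilates the traces in question, constants included. Let $G$ be harmonic with $\partial_\nu G=\lambda$. By Green's formula,
$$0=\langle\lambda,\theta_f\rangle=-\int_\Omega\nabla G\cdot f.$$
In case (ii), $G$ is constant in $\omega_2$, hence in $\Omega$, and $\lambda=0$. In case (iii), $\nabla G$ is rigid and curl-free in $\omega_2$, hence constant there. So $G$ is affine and $\lambda=\xi\cdot\nu$ for a constant vector $\xi$. The Hahn–Banach theorem gives both claims.

Statement (i) is clear for $x\in\omega_2$, using divergence-free $f$. Let $x\notin\omega_2$, and suppose that $\xi\cdot\nabla\theta_f(x)=0$ for all $f\in\mathcal D$. Let $G$ solve $\Delta G=\xi\cdot\nabla\delta_x$ with $\partial_\nu G=0$. As above, $G$ is constant in $\omega_2$, hence in $\Omega\setminus\{x\}$. But $G$ is unbounded near $x$ unless $\xi=0$. ∎

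## Appendix B. Proof of Lemma 3.2

We seek the layer pressure in the form $\sum\varepsilon^{j+1}\Pi_j(x,z)$. Terms with negative index are zero. Identifying powers of $\varepsilon$ gives
$$\partial_zL_j\cdot\nabla d=-\nabla_x\cdot L_{j-1},\tag{B.1}$$
$$(i-\partial_z^2)L_j-\partial_z\Pi_j\nabla d=(2\nabla d\cdot\nabla_x+\Delta d)\partial_zL_{j-1}+\Delta_xL_{j-2}+\nabla_x\Pi_{j-1}.\tag{B.2}$$
On $\Gamma$ we require $L_0|_{z=0}=-V$, and $L_j|_{z=0}=-\nabla q_j$ for $j\ge1$. The terms $\nabla q_j$ contribute only gradients to the equation.

We solve these equations among polynomials in $z$ times $e^{-\sigma z}$. Take $\Pi_0=0$ and $L_0=-e^{-\sigma z}\xi$, where $\xi$ is the extension of $V|_\Gamma$. Suppose that the terms of index less than $j$ are known.

Equation (B.1) determines $L_j\cdot\nabla d$. Whatever the tangential part of $L_j$, the divergence of $\sum_{k\le j}\varepsilon^kL_k$ is $O_b(\varepsilon^j)$. Its flux through $\Gamma$ is therefore $O(\varepsilon^{j+1})$. This flux is a polynomial of degree at most $j$ in $\varepsilon$, so it vanishes. Hence there is a harmonic $q_j$ with $\nabla q_j\cdot\nabla d=-L_j\cdot\nabla d|_{z=0}$ on $\Gamma$.

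The tangential part of (B.2) is an ordinary differential equation in $z$. We solve it with the extension of $-\nabla_\Gamma q_j$ as value at $z=0$. The normal part of (B.2) then determines $\Pi_j$. For $j=1$, this gives (3.2), since $\nabla\cdot\xi=\operatorname{div}_\Gamma V$ on $\Gamma$.

We stop at $j=10$. The resulting field vanishes on $\Gamma$ and satisfies the equation up to $O(\varepsilon^{11})$. Its divergence has zero integral and is $O(\varepsilon^7)$ in $C^3$. We subtract the solution of the stationary Stokes problem with this divergence, no force and zero boundary value. This correction is $O(\varepsilon^7)$ in $C^2$, and the result is $W^\varepsilon$. ∎

## References

[1] A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005).

[2] N. Carreño, S. Guerrero, Local null controllability of the N-dimensional Navier–Stokes system with N−1 scalar controls in an arbitrary control domain, *J. Math. Fluid Mech.* 15 (2013).

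[3] F. W. Chaves-Silva, S. Guerrero, A uniform controllability result for the Keller–Segel system, *Asymptot. Anal.* 92 (2015).

[4] F. W. Chaves-Silva, S. Guerrero, A controllability result for a chemotaxis-fluid model, *J. Differential Equations* 262 (2017); numbering as in arXiv:1603.03231.

[5] J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, *J. Math. Pures Appl.* 75 (1996).

[6] J.-M. Coron, P. Lissy, Local null controllability of the three-dimensional Navier–Stokes system with a distributed control having two vanishing components, *Invent. Math.* 198 (2014).

[7] J.-M. Coron, F. Marbach, F. Sueur, Small-time global exact controllability of the Navier–Stokes equation with Navier slip-with-friction boundary conditions, *J. Eur. Math. Soc.* 22 (2020).

[8] J.-M. Coron, F. Marbach, F. Sueur, P. Zhang, Controllability of the Navier–Stokes equation in a rectangle with a little help of a distributed phantom force, *Ann. PDE* 5 (2019).

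[9] C. De Lellis, L. Székelyhidi, The Euler equations as a differential inclusion, *Ann. of Math.* 170 (2009).

[10] M. Di Francesco, A. Lorz, P. Markowich, Chemotaxis-fluid coupled model for swimming bacteria with nonlinear diffusion: global existence and asymptotic behavior, *Discrete Contin. Dyn. Syst.* 28 (2010).

[11] Y. Giga, Domains of fractional powers of the Stokes operator in $L_r$ spaces, *Arch. Rational Mech. Anal.* 89 (1985).

[12] Y. Giga, H. Sohr, Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier–Stokes equations in exterior domains, *J. Funct. Anal.* 102 (1991).

[13] O. Glass, Exact boundary controllability of 3-D Euler equation, *ESAIM Control Optim. Calc. Var.* 5 (2000).

[14] J.-L. Lions, Exact controllability for distributed systems. Some trends and some problems, in *Applied and Industrial Mathematics*, Kluwer, 1991.

[15] J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954).

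[16] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958).

[17] V. Nersesyan, M. Rissel, Global controllability of Boussinesq flows by using only a temperature control, arXiv:2404.09903.

[18] W. L. Nyborg, Acoustic streaming near a boundary, *J. Acoust. Soc. Am.* 30 (1958).

[19] Lord Rayleigh, On the circulation of air observed in Kundt's tubes, and on some allied acoustical problems, *Philos. Trans. Roy. Soc. London* 175 (1884).

[20] M. Rissel, Global controllability of Boussinesq channel flows only through the temperature, arXiv:2411.02200.

[21] Q. Tao, Y. Yang, Small-time global boundary controllability of chemotaxis–fluid systems under nonnegativity constraints, arXiv:2611.39578.

[22] Y. Tao, Boundedness in a chemotaxis model with oxygen consumption by bacteria, *J. Math. Anal. Appl.* 381 (2011).

[23] I. Tuval, L. Cisneros, C. Dombrowski, C. W. Wolgemuth, J. O. Kessler, R. E. Goldstein, Bacterial swimming and oxygen transport near contact lines, *Proc. Natl. Acad. Sci. USA* 102 (2005).

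[24] M. Winkler, Aggregation vs. global diffusive behavior in the higher-dimensional Keller–Segel model, *J. Differential Equations* 248 (2010).
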